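\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\cro}{cr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sg}{\mathcal{S}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title[On common fixed points of interval maps]{On common fixed points of smooth and piecewise monotone interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boyce and Huneke showed in 1967 that two commuting continuous maps of a compact interval need not have a common fixed point. We prove that there are no such examples among $C^1$ maps or among piecewise monotone maps. More generally, every commuting family of piecewise $C^1$ interval maps has a common fixed point, and so does every commuting family of piecewise monotone interval maps. The proof passes to a transitive model and studies the backward orbit branches which approach a periodic point from one side. These branches form a half-line on which the commuting maps act. From this action we obtain a dichotomy like Ritt's for polynomials: in the model, either every map shares an iterate with the composition of all the maps, or the maps are simultaneous factors of symmetric tent maps. We finish with some open problems.
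\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

An \emph{interval map} is a continuous map of $I=[0,1]$ into itself, and two interval maps $f,g$ \emph{commute} if $f\circ g=g\circ f$. Each of the two maps has fixed points, and each carries the fixed points of the other to fixed points. It is therefore natural to expect a point which is fixed by both. The question whether such a point exists was raised independently by Dyer, Shields and Dubins between 1954 and 1956. Its history is told in~\cite{Brown,McDowell}.

For polynomials the answer is positive by Ritt's classification of commuting pairs~\cite{Ritt}. Cohen gave a positive answer for two open maps~\cite{Cohen}, and Folkman~\cite{Folkman} and Joichi~\cite{Joichi} showed that one open map suffices. Other positive results assume small Lipschitz constants~\cite{DeMarr}, or simple dynamics for one of the maps~\cite{Boyce71,Cano}. In general the answer is negative. Counterexamples were found by Boyce~\cite{Boyce} and Huneke~\cite{Huneke}, and one of Huneke's pairs is even Lipschitz.

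These counterexamples are not smooth and they oscillate infinitely often. Thus they leave the question unanswered in the two classes of maps most used in one-dimensional dynamics.

\begin{problem}\label{prob:main}
Must two commuting $C^1$ interval maps have a common fixed point? Must two commuting piecewise monotone interval maps have one?
\end{problem}

Both questions are cases of the problem, posed in~\cite[Question 2]{McDowell} and in~\cite{AM}, of finding conditions which guarantee a common fixed point. The best earlier results known to us are the following. Schwartz proved in 1965 that if $f$ is $C^1$, then some fixed point of $f$ is \emph{periodic} for $g$~\cite{Schwartz}. Anu\v{s}i\'c and Mouron obtained a common fixed point for piecewise monotone maps under the additional hypothesis of \emph{strong commutativity}, $f\circ g^{-1}=g^{-1}\circ f$~\cite{AM}. This hypothesis already fails for the symmetric tent maps with $4$ and $6$ laps.

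We answer both parts of Problem~\ref{prob:main} affirmatively in Section~\ref{sec:fixed}. The result holds for commuting families of any cardinality, and $C^1$ can be weakened to piecewise $C^1$ (Theorem~\ref{th:main}). Flat critical points, intervals of constancy and, in the smooth case, infinitely many turning points are all allowed. For finitely many maps we need a hypothesis only on their composition (Theorem~\ref{th:general}).

Anu\v{s}i\'c and Mouron also asked for an analogue of Ritt's theorem.

\begin{problem}\cite{AM2}\label{prob:classify}
Classify the commuting pairs of piecewise monotone interval maps.
\end{problem}

Strongly commuting pairs were described in~\cite{AM}, and pairs containing a unimodal map were studied in~\cite{Plakhotnyk}. We do not solve Problem~\ref{prob:classify} in full, but in Section~\ref{sec:exact} we prove Ritt's dichotomy, up to semiconjugacy, whenever the composition of the maps is topologically exact. This dichotomy is the main step towards the fixed point theorem.

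Our use of a transitive model follows Hant\'akov\'a and Roth~\cite{HR}. To locate the limits of backward orbit branches, they pass to Blokh's transitive model of a basic set~\cite{Blokh}, where small one-sided neighborhoods have large images. They also pull points back into a one-sided neighborhood of a periodic point over which the graph of an iterate lies above the diagonal; see also~\cite{KMS}. Similar branches appear in our model for the composition of the commuting maps, and we consider all of them at once. They form a half-line, and suitable iterates of the commuting maps act on it by homeomorphisms.

Several other ideas are borrowed. That commuting maps permute the fixed points of their composition is the basis of Baxter's work~\cite{Baxter}. Our parametrization of the half-line is a topological version of the Poincar\'e function, used for commuting rational maps by Fatou, Julia and Eremenko, see~\cite{Eremenko}. The way we produce and glue local periods in Section~\ref{sec:periodicity} is adapted from Krebs's proof of Cobham's theorem~\cite{Krebs}. The induced homeomorphisms of an inverse limit in Section~\ref{sec:iterates} appear in this context in~\cite{Boronski}.

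Section~\ref{sec:terminology} fixes the notation. Section~\ref{sec:models} reduces the fixed point problem to systems with an exact composition, and Section~\ref{sec:exact} describes those systems. The fixed point theorems are proved in Section~\ref{sec:fixed}, and Section~\ref{sec:open} lists some remaining questions.

\section{Terminology}\label{sec:terminology}

Intervals are nonempty and compact unless the notation or the word \emph{half-line} says otherwise. We often write $fg$ for $f\circ g$. A set $A$ is \emph{invariant} for $f$ if $f(A)\subset A$. A \emph{one-sided neighborhood} of $z$ is an interval $[z,z+\eta]$ or $[z-\eta,z]$ with $\eta>0$. The endpoints of $I$ have only one side. A \emph{backward orbit branch} for $f$ is a sequence $(x_n)_{n\geq0}$ with $f(x_{n+1})=x_n$ for all $n$.

Monotone means non-increasing or non-decreasing. An interval map is \emph{piecewise monotone} (resp.\ \emph{piecewise $C^1$}) if $I$ is a finite union of non-degenerate intervals on each of which it is monotone (resp.\ $C^1$). It is \emph{exact} if every non-degenerate interval is mapped onto $I$ by some iterate.

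A \emph{commuting system} is a finite sequence $f_1,\ldots,f_k$ of pairwise commuting interval maps. Its \emph{product} is $h=f_1\cdots f_k$, and $\Sg$ denotes the semigroup generated by the $f_i$ and the identity. Note that
\begin{equation}\label{eq:divide}
\text{for each $u\in\Sg$ and all large $n$ there is $v\in\Sg$ with $vu=h^n$.}
\end{equation}
The system is \emph{irreducible} if no interval other than $I$, degenerate or not, is invariant for all the $f_i$. An irreducible system has no common fixed point. All its maps are surjective, because $u(I)$ is an invariant interval for each $u\in\Sg$.

A system $\bar f_1,\ldots,\bar f_k$ is a \emph{monotone factor} of $f_1,\ldots,f_k$ if $\pi f_i=\bar f_i\pi$ for all $i$ and some non-decreasing continuous surjection $\pi:I\to I$. Any partition of $I$ into more than one interval, such that each $f_i$ maps classes into classes, defines a monotone factor. A monotone factor of an irreducible system is irreducible, since $\pi^{-1}$ takes invariant intervals to invariant intervals.

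For a continuous map $\psi$ from an interval $J$ to $I$, the \emph{crossing number} $\cro(\psi,J)$ is the largest number of subintervals of $J$ with disjoint interiors, each mapped by $\psi$ onto $I$. It is finite by uniform continuity. If $\rho:J'\to J$ is a continuous surjection, then each non-degenerate subinterval of $J$ is the image of a subinterval of $J'$ whose interior goes to its interior. Therefore
\begin{equation}\label{eq:cr}
\cro(\psi\rho,J')\geq\cro(\psi,J).
\end{equation}
We write $\ent(f)$ for topological entropy and use the following standard facts~\cite[Chapter 4]{Ruette}. Entropy is finite for Lipschitz maps and for piecewise monotone maps. It does not increase on passing to restrictions or factors, and $\ent(f^n)=n\ent(f)$. Finally, the horseshoe bound gives
\begin{equation}\label{eq:horseshoe}
\cro(f^n,I)\leq \exp(n\ent(f)).
\end{equation}

Apart from finite entropy, the only consequence of smoothness which we need is the following.

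\begin{definition}\label{def:regular}
An interval map $h$ is \emph{regular} if for each $n\geq1$, each fixed point $z$ of $h^n$ and each side of $z$, there is a one-sided neighborhood $U$ of $z$ on that side such that
\begin{enumerate}
\item[(a)] $h^n$ is monotone on $U$, or
\item[(b)] $(h^n(x)-x)(x-z)<0$ for all $x\in U\setminus\{z\}$.
\end{enumerate}
\end{definition}

\section{Irreducible systems and their exact models}\label{sec:models}

Blokh's model of a basic set is obtained by collapsing the intervals which the dynamics never makes large. We need a model of this kind for the product $h$ which is a factor for all the $f_i$ at once, so we construct it directly. The next theorem is proved in Section~\ref{sec:construction}.

\begin{theorem}[Exact Models]\label{th:model}
Suppose that a commuting system has no common fixed point and that its product is regular and has finite entropy. Then its restriction to some non-degenerate invariant interval has a monotone factor with the same three properties whose product is exact.
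\end{theorem}

\subsection{Regular maps}

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item A composition of piecewise $C^1$ interval maps is regular and has finite entropy. So does a composition of piecewise monotone interval maps.
\item Regularity passes to restrictions to non-degenerate invariant intervals and to monotone factors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Compositions of piecewise monotone maps are piecewise monotone, so they have finite entropy and always satisfy (a).

For the smooth case, consider the Lipschitz interval maps which, on each side of each point, either are strictly monotone on a one-sided neighborhood or have one-sided derivative zero. This class contains the piecewise $C^1$ maps. It is closed under composition. Indeed, if $v$ has derivative zero on some side of $x$, then so does $uv$, because $u$ is Lipschitz. If $v$ is strictly monotone there, then it takes this side to a side of $v(x)$, and $uv$ inherits the alternative which $u$ satisfies on that side, because $v$ is Lipschitz. Finally, a zero one-sided derivative at a fixed point implies (b).

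(2): The claim about restrictions is clear. Let $\pi h=\bar h\pi$ with $\pi$ as above. By symmetry it suffices to treat the right side of a fixed point $\bar z<1$ of $\bar h^n$. The fiber $[a,b]=\pi^{-1}(\bar z)$ is invariant for $h^n$. There is $\eta>0$ such that either $h^n$ is monotone on $[b,b+\eta]$, or $h^n(x)<x$ on $(b,b+\eta]$. This follows from regularity if $h^n(b)=b$, and from continuity if $h^n(b)<b$.

Note that $\pi(b+\eta)>\bar z$. In the first case $\bar h^n$ is monotone on $[\bar z,\pi(b+\eta)]$. In the second case let $\bar z<\bar x<\pi(b+\eta)$ and $x=\min\pi^{-1}(\bar x)$. Then $h^n(x)<x$, and so $\bar h^n(\bar x)<\bar x$.
\end{proof}

\subsection{Construction of the model}\label{sec:construction}
The construction needs a map in $\Sg$ with two crossings. We first see what happens when there is none.

\begin{lemma}\label{lem:one}
Suppose that a system is irreducible and that $\cro(u,I)=1$ for all $u\in\Sg$. Then each $u\in\Sg$ maps $\{0,1\}$ onto itself and $(0,1)$ into itself, and some $r\in\Sg$ exchanges $0$ and $1$.
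\end{lemma}

\begin{proof}
If an interval is minimal among those mapped by $u$ onto $I$, then $u$ maps its endpoints onto $\{0,1\}$ and its interior into $(0,1)$. Distinct minimal intervals thus have disjoint interiors. By hypothesis there is only one, say $C_u$, and it lies in every interval which $u$ maps onto $I$.

Let $u,v\in\Sg$. Since $uv(C_v)=I$ we have $C_{uv}\subset C_v$, and likewise $C_{uv}\subset C_u$. Hence $C=\bigcap_{u\in\Sg}C_u$ is a nonempty interval. If $K$ is an interval with $v(K)=C_u$, then $C_{uv}\subset K$, and so $v(C)\subset v(C_{uv})\subset C_u$. Thus $C$ is invariant, and irreducibility gives $C=I$. So $C_u=I$ for all $u$, which is the first claim. The second holds because $0$ is not a common fixed point.
\end{proof}

\begin{lemma}\label{lem:two}
An irreducible system with a regular product has a monotone factor in which $\cro(u,I)\geq2$ for some $u\in\Sg$.
\end{lemma}

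\begin{proof}
Assume the contrary. Then Lemma~\ref{lem:one} applies to the system and to all its monotone factors. Fix $r$ as in that lemma. Call an interval $J$ \emph{thin} if it contains $0$ or $1$ and $u(J\cup r(J))\neq I$ for every $u\in\Sg$.

\emph{Step 1: We may assume that all thin intervals are degenerate.} The intervals $\{0\}$ and $\{1\}$ are thin, and elements of $\Sg$ take thin intervals to thin intervals. For $e\in\{0,1\}$ let $J_e$ be the closure of the union of the thin intervals containing $e$. Then $u(J_e)\subset J_{u(e)}$ for $u\in\Sg$, so $J_0\cap J_1$ is invariant. We have $J_0\neq I$, since $[0,x]\cup r([0,x])=I$ for $x$ near $1$. By irreducibility $J_0\cap J_1=\emptyset$.

Collapsing each of $J_0,J_1$ to a point gives a monotone factor, in which the map induced by $r$ still exchanges the endpoints. The preimage of a thin interval of the factor is thin, and so lies in $J_0$ or $J_1$. By Lemma~\ref{lem:regular} we may replace the system by this factor.

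\emph{Step 2: Both endpoints are repelling for $G=h^2$.} The map $G$ fixes $0$ and $1$. Let $x>0$ be so small that $Y=[0,x]\cup r([0,x])$ is not all of $I$. If $[0,x]$ were invariant for $G$, then so would be $Y$, and~\eqref{eq:divide} would show that $[0,x]$ is thin. So $[0,x]$ is not invariant. This excludes alternative (b) of Definition~\ref{def:regular} at $0$. Hence $G$ is non-decreasing near $0$, and it follows that $G(x)>x$ for all small $x>0$. In the same way $G(x)<x$ for all $x<1$ near $1$.

\emph{Step 3: The system is not irreducible.} Choose $\eta_0\in(0,\frac12)$ such that $x<G(x)<\frac12$ on $(0,\eta_0]$ and $\frac12<G(x)<x$ on $[1-\eta_0,1)$. Since $G$ preserves $(0,1)$, there is $\eta\in(0,\eta_0)$ such that $L=[\eta,1-\eta]$ contains $G([\eta_0,1-\eta_0])$. Then $G(L)\subset L$, and every compact subset of $(0,1)$ is mapped into $L$ by some iterate of $G$. The interval $K=\bigcap_nG^n(L)$ satisfies $G(K)=K$. Each $f_i(K)$ is a compact subset of $(0,1)$ which $G$ maps onto itself. It therefore lies in $L$, and hence in $K$. This contradicts irreducibility.
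\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:model}]
By Zorn's lemma there is a minimal interval invariant for all the $f_i$. It is non-degenerate, as there is no common fixed point. So after rescaling we may assume that the system is irreducible. By Lemmas~\ref{lem:regular} and~\ref{lem:two} we may also assume that $u(K_1)=u(K_2)=I$ for some $u\in\Sg$ and some intervals with $\max K_1\leq\min K_2$.

Call an interval $J$ \emph{large} if $v(J)=I$ for some $v\in\Sg$, and \emph{small} otherwise. By~\eqref{eq:divide}, $J$ is large if and only if $h^n(J)=I$ for some $n$. Images of small intervals under $\Sg$ are small. We make two further observations.

First, the union of two intersecting small intervals $A,B$ is small. Otherwise $v(A)\cup v(B)=I$ for some $v\in\Sg$. These two small intervals then have the form $[0,a]$ and $[b,1]$ with $b\leq a$. But $K_1\subset[0,a]$ or $K_2\subset[b,1]$, which is a contradiction.

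Second, if $[x,y]$ is large, then so is some compact subinterval of $(x,y)$. Indeed $\cro(u^2,I)\geq4$, so there is a large interval $K\subset(0,1)$. If $v([x,y])=I$, then $v([x+\eta,y-\eta])\supset K$ for small $\eta>0$.

Write $x\sim y$ if the interval with endpoints $x,y$ is small. The two observations show that this is an equivalence relation whose classes are closed intervals. Each $f_i$ maps classes into classes, and $0\not\sim1$. In the resulting monotone factor every non-degenerate interval has a large preimage, so the product is exact. The factor is irreducible, and its product is regular and has finite entropy.
\end{proof}

\section{On commuting systems with an exact product}\label{sec:exact}

Two kinds of commuting systems are easy to write down: iterates of one map, and the symmetric tent maps $T_n$, where $T_n(x)$ is the distance from $nx$ to $2\Z$. Our next theorem says that every system produced by Theorem~\ref{th:model} would have to resemble one of these.

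\begin{theorem}[Dichotomy]\label{th:dichotomy}
Let $f_1,\ldots,f_k$ be a commuting system whose product $h$ is exact, regular and of finite entropy. Then at least one of the following holds.
\begin{enumerate}
\item For each $i$ there are integers $a\geq1$ and $b\geq0$ with $f_i^a=h^b$.
\item There are a continuous, even, $2$-periodic surjection $\Psi:\R\to I$ and integers $a_i\geq1$ and $b_i$ such that, for all $i,j$ and $t$,
\[
f_i(\Psi(t))=\Psi(a_it+b_i),\qquad (a_i-1)b_j\equiv(a_j-1)b_i\pmod 2.
\]
\end{enumerate}
\end{theorem}

In case (2) the map $\Psi|_{[0,1]}$ semiconjugates $T_{a_i}$ or $1-T_{a_i}$ to $f_i$, according to the parity of $b_i$. One cannot ask for a conjugacy.

\begin{example}
Let $\psi$ take the values $0,\frac12,0,\frac12,1$ at $0,\frac14,\frac12,\frac34,1$ and be linear in between, so that $T_2\psi=T_4$. Put $f_1=\psi T_2$ and $f_2=\psi T_6$. Then $f_1\psi=\psi T_4$ and $f_2\psi=\psi T_{12}$, so $f_1,f_2$ commute and their product is exact. Case (1) fails, because $T_2f_1=T_4T_2$ and $T_2h=T_{48}T_2$. But $f_1$ has a local maximum with value $\frac12$ at an interior point, so it is not conjugate to any $T_n$ or $1-T_n$.
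\end{example}

The hypotheses of Theorem~\ref{th:dichotomy} are assumed until the end of Section~\ref{sec:exact}. By exactness and~\eqref{eq:divide}, each $u\in\Sg$ is surjective and is not constant on any non-degenerate interval.

\subsection{Backward orbit branches at a common periodic point}

\begin{lemma}\label{lem:point}
\begin{enumerate}
\item For every $n$, each non-degenerate interval contains a non-degenerate subinterval on which $h^n$ is injective.
\item There are $p<1$ and $m\geq1$ such that each $f_i^m$ fixes $p$ and is strictly increasing on a right-hand neighborhood of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $h^n$ has finitely many fixed points. Otherwise they accumulate on a fixed point $z$ from one side. By regularity $h^n$ is monotone near $z$ on that side. So it has arbitrarily short non-degenerate invariant intervals, contrary to exactness.

Let $D_n$ be the finite set of pairs $(z,T)$, where $h^n(z)=z$ and $T$ is a side of $z$ on which $h^n$ is strictly increasing near $z$. Let $J$ be a non-degenerate interval. Applying exactness to two disjoint subintervals of $\Int J$, we find $n$ and $0<a<b<1$ in $\Int J$ with $h^n(a)=0$ and $h^n(b)=1$. If $z$ is the largest fixed point of $h^n$ in $[a,b]$, then $h^n(x)>x$ on $(z,b]$. By regularity $(z,\text{right})\in D_n$. Every iterate of $h^n$, and hence every iterate of $h$, is injective on some right-hand neighborhood of $z$. This proves (1).

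Now fix $n$ and $p$ with $(p,\text{right})\in D_n$, and let $(z,T)\in D_n$. Since $h^n=vf_i$ for some $v\in\Sg$, the map $f_i$ is injective near $z$ on the side $T$. It takes this side to a side $T'$ of $f_i(z)$ and locally conjugates $h^n$ on the first side to $h^n$ on the second. So $(f_i(z),T')\in D_n$. Thus $\Sg$ acts on $D_n$. As $h^n$ acts as the identity, each $f_i$ acts as a permutation, and (2) holds with $m=(\#D_n)!$.
\end{proof}

Fix such $p$ and $m$, and put $g_i=f_i^m$ and $H=h^m$. Choose $q\in(p,1)$ so that $H$ is strictly increasing on $[p,q]$. No interval $[p,x]$ with $p<x\leq q$ is invariant for $H$, so $H(x)>x$ on $(p,q]$. Let $q_1\in(p,q)$ satisfy $H(q_1)=q$. Take an increasing homeomorphism $\varphi:[\frac12,1]\to[q_1,q]$ and extend it by $\varphi(0)=p$ and the rule
\begin{equation}\label{eq:poincare}
\varphi(2s)=H(\varphi(s)),
\end{equation}
using the inverse of $H|_{[p,q_1]}$ for arguments below $\frac12$. We get a continuous map $\varphi:[0,\infty)\to I$ whose restriction $\varphi_0:[0,1]\to[p,q]$ is an increasing homeomorphism. The sequences $(\varphi(2^{-n}s))_{n\geq0}$ with $s>0$ are precisely the backward orbit branches for $H$ which converge to $p$ strictly from the right.

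On $[0,2^n]$ we have $\varphi(s)=H^n\varphi_0(2^{-n}s)$. So exactness and Lemma~\ref{lem:point} give two properties of every non-degenerate interval $K\subset[0,\infty)$:
\begin{enumerate}
\item[(P1)] $\varphi(2^nK)=I$ for all large $n$, and in particular $\varphi$ is not constant on $K$;
\item[(P2)] $\varphi$ is injective on some non-degenerate subinterval of $K$.
\end{enumerate}

For small $s$ put $A_i(s)=\varphi_0^{-1}g_i\varphi_0(s)$. This function is strictly increasing and satisfies $A_i(2s)=2A_i(s)$ near $0$. It therefore extends to an increasing homeomorphism of $[0,\infty)$ with
\begin{equation}\label{eq:A}
A_i(2s)=2A_i(s),\qquad \varphi A_i=g_i\varphi .
\end{equation}
Let $\bar A_i$ be the homeomorphism induced by $A_i$ on the circle obtained from $(0,\infty)$ by identifying $s$ with $2s$.

\subsection{Finite entropy excludes wandering arcs}
A non-degenerate arc is \emph{wandering} for a circle homeomorphism if its forward images are pairwise disjoint.

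\begin{lemma}\label{lem:wandering}
No $\bar A_i$ has a wandering arc.
\end{lemma}

\begin{proof}
Suppose that a non-degenerate interval $K\subset(1,2)$ projects to a wandering arc. For $j\geq0$ choose $e_j\in\Z$ so that $B_j=2^{e_j}A_i^j$ satisfies $1\leq B_j(1)<2$. The intervals $B_j(K)$ are pairwise disjoint and lie in $[1,4]$.

By (P1) there are $N\geq0$ and an interval $K'\subset K$ with $\varphi(2^NK')=[p,q]$. The formula $\rho(s)=2^{-N}\varphi_0^{-1}(\varphi(2^Ns))$ defines a continuous surjection $\rho:K'\to[0,2^{-N}]$ with $\varphi(2^N\rho(s))=\varphi(2^Ns)$. For $\ell\geq N-e_j$, equations~\eqref{eq:poincare} and~\eqref{eq:A} give
\[
\varphi(2^\ell B_j(s))=H^{\ell+e_j-N}g_i^j(\varphi(2^Ns))\qquad(s\geq0).
\]
Hence $\varphi(2^\ell B_j(s))=\varphi(2^\ell B_j(\rho(s)))$ for $s\in K'$. Put $c(\ell)=\cro(\varphi,[0,2^\ell])$. Since $B_j([0,2^{-N}])\supset[0,2^{-N}]$, inequality~\eqref{eq:cr} yields
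\[
\cro(\varphi,2^\ell B_j(K'))\geq c(\ell-N).
\]
Given $M\geq1$, we add these inequalities over $0\leq j<M$ and get $c(\ell+2)\geq Mc(\ell-N)$ for all large $\ell$. But $c(\ell)=\cro(H^\ell,[p,q])$, and this is positive for large $\ell$. By~\eqref{eq:horseshoe} we obtain $\ent(H)\geq(\log M)/(N+2)$. As $N$ does not depend on $M$, the entropy of $h$ is infinite, a contradiction.
\end{proof}

\begin{proposition}\label{prop:linear}
If case \textup{(1)} of Theorem~\ref{th:dichotomy} fails, then $\varphi$ can be chosen so that, besides~\eqref{eq:poincare},
\begin{equation}\label{eq:lambda}
\varphi(\lambda s)=g(\varphi(s))\qquad(s\geq0)
\end{equation}
for some $g\in\Sg$ and some $\lambda>1$ with $\log\lambda/\log2$ irrational.
\end{proposition}

\begin{proof}
By Poincar\'e's classification~\cite[Chapter 11]{KH}, an orientation-preserving circle homeomorphism without wandering arcs either has finite order or is conjugate to an irrational rotation.

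If $\bar A_i$ has finite order $n$, then $A_i^n(s)=2^cs$ for some $c\in\Z$. A negative $c$ would give $g_i^nH^{-c}=\mathrm{id}$, which is impossible since $H$ is not injective. So $c\geq0$ and $g_i^n\varphi=H^c\varphi$. As $\varphi$ is surjective, $f_i^{mn}=h^{mc}$.

Therefore some $\bar A_i$ is conjugate to an irrational rotation. We may take the conjugacy to preserve orientation and to fix the class of $1$. It lifts to an increasing homeomorphism $\gamma$ of $[0,\infty)$ with $\gamma(1)=1$, $\gamma(2s)=2\gamma(s)$ and $\gamma A_i\gamma^{-1}(s)=\lambda_0s$, where $\log\lambda_0/\log2$ is irrational. Replace $\varphi$ by $\varphi\gamma^{-1}$, and put $g=g_iH^n$ and $\lambda=2^n\lambda_0$ for a large $n$.
\end{proof}

From now on we assume~\eqref{eq:lambda}.

\subsection{Symmetries and periodicity}\label{sec:periodicity}
A \emph{symmetry} is an increasing homeomorphism $\tau$ between two non-degenerate intervals or half-lines in $(0,\infty)$ such that $\varphi\tau=\varphi$. Let
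\[
\Sigma=\{2^a\lambda^b:a,b\in\Z,\ a,b\geq0\}=\{\alpha_1<\alpha_2<\cdots\}.
\]
The irrationality of $\log\lambda/\log2$ implies that $\alpha_{n+1}/\alpha_n\to1$. For $\alpha=2^a\lambda^b\in\Sigma$ we have $\varphi(\alpha s)=H^ag^b(\varphi(s))$. So if $\tau$ is a symmetry on $V$, then $\tau_\alpha(s)=\alpha\tau(s/\alpha)$ is a symmetry on $\alpha V$.

We encode $\varphi$ by an infinite word. Call $t$ a \emph{marker} if $\varphi(t)=1$ and there is $t'<t$ with $\varphi(t')=0$ and $\varphi<1$ on $(t',t)$. Any interval on which $\varphi$ takes the value $0$ and later the value $1$ contains a marker, and there is a zero of $\varphi$ between any two markers. So the markers form a sequence $t_0<t_1<\cdots$ tending to infinity. Let the \emph{letter} $w_j$ be the class of the function $\varphi|_{[t_j,t_{j+1}]}$ up to composition on the right with increasing homeomorphisms. We do not assume that the number of distinct letters is finite.

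\begin{lemma}\label{lem:symmetry}
Let $\tau$ be a symmetry.
\begin{enumerate}
\item If $\tau$ has a fixed point, then it is the identity.
\item If the domain of $\tau$ contains $t_{a-1},\ldots,t_b$, where $a\leq b$, then there is $\nu\in\Z$ such that $\tau(t_j)=t_{j+\nu}$ for $a\leq j\leq b$ and $w_{j+\nu}=w_j$ for $a\leq j<b$. If $\tau$ is not the identity, then $\nu\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Otherwise some fixed point $s_0$ has a one-sided neighborhood in the domain with no other fixed points. On a smaller one the iterates of $\tau$ or of $\tau^{-1}$ converge to $s_0$. Then $\varphi$ is constant there, contrary to (P1).

(2): For $a\leq j\leq b$, the point $t'$ in the definition of the marker $t_j$ lies in $(t_{j-1},t_j)$, so $\tau(t_j)$ is a marker. For the same reason $\tau^{-1}$ would take a marker in $(\tau(t_j),\tau(t_{j+1}))$ to a marker in $(t_j,t_{j+1})$. So consecutive markers go to consecutive markers, which gives $\nu$ and the equality of the letters. The last claim follows from (1).
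\end{proof}

A sequence has \emph{period $a$ on a block} $X$ of consecutive integers if $w_j=w_{j+a}$ whenever $j,j+a\in X$. We use the following elementary lemma of Fine--Wilf type.

\begin{lemma}\cite[Section 2]{Krebs}\label{lem:overlap}
If a sequence has period $a$ on a block $X$ and period $b$ on a block $Y$, and if $\#(X\cap Y)\geq a+b$, then it has both periods on $X\cup Y$.
\end{lemma}

\begin{proposition}\label{prop:periodic}
The sequence $(w_j)$ is eventually periodic.
\end{proposition}

\begin{proof}
\emph{Step 1: There is a symmetry other than the identity.} Put $J_1=[\frac12,1]$. By (P1) and (P2) we can choose non-degenerate intervals $J_2,J_3$, each strictly to the right of the previous one, such that $\varphi$ is injective on each and $\varphi(J_3)\subset\varphi(J_2)\subset\varphi(J_1)$. After shrinking $J_1$ and $J_2$, all three have the same image. On two of them $\varphi$ has the same orientation. This gives a symmetry $\tau:V\to V'$ between disjoint intervals.

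Suppose that $\tau(s)=cs$ for a constant $c$. Then $c\neq1$, and $\varphi(cs)=\varphi(s)$ on $\bigcup_n\alpha_nV$. This set contains a half-line, so Lemma~\ref{lem:symmetry} finishes the proof. We may therefore fix an interval $V_0\subset\Int V$ on which $\tau(s)/s$ is not constant. For the rest of the proof we measure lengths and distances in the coordinate $\log s$, and we let $L$ be the length of $V_0$.

\emph{Step 2: There is a symmetry $\delta$ on an interval $W$ of length $L$ such that}
\begin{equation}\label{eq:delta}
\varphi(W)=I\qquad\text{and}\qquad 0<|\log\delta(s)-\log s|<L/100\quad(s\in W).
\end{equation}
Put $\epsilon_n=\alpha_{n+1}/\alpha_n$. For large $n$ the symmetry $\delta^{(n)}=(\tau_{\alpha_{n+1}})^{-1}\tau_{\alpha_n}$ is defined on $\alpha_nV_0$, where it is given by
\[
\delta^{(n)}(\alpha_ns)=\alpha_{n+1}\,\tau^{-1}\big(\tau(s)/\epsilon_n\big)\qquad(s\in V_0).
\]
Hence $\delta^{(n)}(\alpha_ns)/(\alpha_ns)\to1$ uniformly on $V_0$. If $\delta^{(n)}$ is the identity on $\alpha_nV_0$, then the continuous function $\tau(s)/s$ takes equal values at $s$ and $s/\epsilon_n$ for all $s\in V_0$. Since $1<\epsilon_n\to1$ and this function is not constant on $V_0$, that happens for only finitely many $n$. By Lemma~\ref{lem:symmetry}, $\delta^{(n)}$ has no fixed point when $n$ is large, and so it satisfies the inequalities in~\eqref{eq:delta}. By (P1), rescaling it by a large power of $2$ gives $\varphi(W)=I$ as well.

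\emph{Step 3: Local periods.} For every $\alpha\in\Sigma$ the symmetry $\delta_\alpha$ on $\alpha W$ also satisfies~\eqref{eq:delta}. Let $W'\subset\alpha W$ be an interval of length $L/50$. Repeated application of $\delta_\alpha$ or of its inverse moves any point of $\alpha W$ into $W'$ without leaving $\alpha W$. Therefore $\varphi(W')=I$. It follows that every subinterval of $\alpha W$ of length $L/25$ contains a marker.

Let $W^\circ$ be the middle half of $W$ and put $X_n=\{j:t_j\in\alpha_nW^\circ\}$. There are markers in $\alpha_nW$ on both sides of $\alpha_nW^\circ$. So Lemma~\ref{lem:symmetry} gives $\nu_n\neq0$ such that
\[
\delta_{\alpha_n}(t_j)=t_{j+\nu_n},\qquad w_{j+\nu_n}=w_j\qquad(j\in X_n).
\]
In particular $(w_j)$ has period $|\nu_n|$ on $X_n$.

\emph{Step 4: Gluing.} There is $n_0$ such that for $n\geq n_0$ the interval $\alpha_nW^\circ\cap\alpha_{n+1}W^\circ$ has length at least $L/4$. It contains a marker $t_j$ within $L/50$ of its center. By~\eqref{eq:delta} it also contains $t_{j+2\nu_n}$ and $t_{j+2\nu_{n+1}}$. Hence
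\[
\#(X_n\cap X_{n+1})\geq2\max\{|\nu_n|,|\nu_{n+1}|\}.
\]
By Lemma~\ref{lem:overlap} and induction, $(w_j)$ has period $\min\{|\nu_{n_0}|,\ldots,|\nu_n|\}$ on $X_{n_0}\cup\cdots\cup X_n$. These minima are eventually constant, and the blocks cover all large integers.
\end{proof}

\subsection{From periodicity to tent maps}

\begin{lemma}\label{lem:circle}
There are integers $d,e\geq2$ with $\log d/\log e$ irrational and a continuous $1$-periodic surjection $\Psi:\R\to I$ such that
\begin{equation}\label{eq:circle}
\Psi(dt)=H(\Psi(t)),\qquad\Psi(et)=g(\Psi(t))\qquad(t\in\R).
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the least eventual period of $(w_j)$, so that $P$ divides every eventual period. Choose $j_0$ with $w_{j+P}=w_j$ for $j\geq j_0$. By the definition of the letters, there are a continuous $1$-periodic surjection $\Psi:\R\to I$ and an increasing homeomorphism $\beta:[t_{j_0},\infty)\to[0,\infty)$ such that $\beta(t_{j_0+nP})=n$ and $\varphi=\Psi\beta$.

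Let $\eta$ be an increasing homeomorphism between half-lines in $[0,\infty)$ with $\Psi\eta=\Psi$. The symmetry $\beta^{-1}\eta\beta$ shifts the indices of all large markers by a multiple $nP$ of $P$. So $\eta(t)=t+n$ at large integers $t$. By Lemma~\ref{lem:symmetry}(1), the same holds for all large real $t$.

Put $B(t)=\beta(2\beta^{-1}(t))$ and $C(t)=\beta(\lambda\beta^{-1}(t))$. These maps commute, and $\Psi B=H\Psi$, $\Psi C=g\Psi$. Applying the previous paragraph to $\eta(t)=B(B^{-1}(t)+1)$, and likewise for $C$, we find positive integers $d,e$ with
\[
B(t+1)=B(t)+d,\qquad C(t+1)=C(t)+e
\]
for all large $t$. We use these rules to extend $B$ and $C$ from large arguments to homeomorphisms of $\R$. By periodicity the relations $BC=CB$, $\Psi B=H\Psi$ and $\Psi C=g\Psi$ hold on $\R$.

Let $J\subset\R$ be a non-degenerate interval. Then $\Psi(J)$ is non-degenerate, so exactness and~\eqref{eq:cr} give $\cro(\Psi,B^n(J))=\cro(H^n\Psi,J)\to\infty$. Thus the ordinary length of $B^n(J)$ tends to infinity, and in particular $d\geq2$. As $B(t)-dt$ is bounded, the maps $d^{-n}B^n$ converge uniformly to a non-decreasing map $\gamma$ with $\gamma(t+1)=\gamma(t)+1$ and $\gamma B=d\gamma$. If $\gamma$ were constant on $J$, it would be constant on the arbitrarily long intervals $B^n(J)$. So $\gamma$ is a homeomorphism.

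After changing the variable by $\gamma$ we have $B(t)=dt$. Since $C(t)-et$ is bounded and $C(t)=d^{-n}C(d^nt)$ for all $n$, we also have $C(t)=et$. Finally, suppose that $d^a=e^b$ with integers $a,b\geq0$. Then $B^a=C^b$, so $2^a=\lambda^b$ and $a=b=0$. Hence $e\geq2$ and $\log d/\log e$ is irrational.
\end{proof}

So far only $H$ and $g$ have been lifted to affine maps. To lift the $f_i$ themselves we show that $\Psi$ is essentially unique.

\begin{lemma}\label{lem:unique}
Let $\Phi:\R\to I$ be any continuous $1$-periodic surjection satisfying the equations~\eqref{eq:circle}. Then $\Phi(t)=\Psi(at+b)$ on $\R$ for some $a>0$ and $b\in\R$.
\end{lemma}

\begin{proof}
Put $q'=\varphi(1/(2\lambda))$. Both $H$ and $g$ fix $p$, are strictly increasing on $[p,q']$, and move $q'$ to the right. Let $R$ be the set of those $r\in\R$ for which there is $r'>r$ with
\[
\Phi(r)=p,\qquad\Phi(r')=q',\qquad p<\Phi<q'\ \text{ on }(r,r').
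\]
The set $R$ is nonempty because $\Phi$ is periodic and surjective. The intervals $(r,r')$ are pairwise disjoint and their lengths are bounded below, so $R$ is finite modulo $1$. By~\eqref{eq:circle} we have $dR\subset R$ and $eR\subset R$. Two commuting self-maps of a finite set have a common periodic point. Hence there are $r\in R$ and $N\geq1$ with $d^Nr\equiv e^Nr\equiv r\pmod1$.

For small $t>0$ put $\kappa(t)=\varphi_0^{-1}(\Phi(r+t))>0$. From~\eqref{eq:poincare}, \eqref{eq:lambda} and~\eqref{eq:circle} we get, for small $t$,
\[
\kappa(d^Nt)=2^N\kappa(t),\qquad\kappa(e^Nt)=\lambda^N\kappa(t).
\]
Extend $\kappa$ to $(0,\infty)$ by the first equation. Then the second equation and the identity $\Phi(r+t)=\varphi(\kappa(t))$ hold for all $t>0$.

Let $\theta=\log2/\log d$. The positive continuous function $\kappa(t)/t^\theta$ is invariant under $t\mapsto d^Nt$, so it is bounded away from $0$ and $\infty$. Under $t\mapsto e^Nt$ it is multiplied by a constant, which must therefore be $1$. As $d^N$ and $e^N$ generate a dense multiplicative subgroup of $(0,\infty)$, the function is constant. Thus for some $c>0$,
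\[
\Phi(r+t)=\varphi(ct^\theta)\qquad(t\geq0).
\]
The same formula holds for $\Psi$, with other values of $r$ and $c$. So there are $a>0$ and $b$ such that $F(t)=\Psi(at+b)$ agrees with $\Phi$ on a half-line. The periodic function $F(t+1)-F(t)$ vanishes on a half-line, hence everywhere. Then $F-\Phi$ is periodic, and it vanishes for the same reason.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dichotomy}]
Suppose that (1) fails, and take $\Psi$ from Lemma~\ref{lem:circle}. Lemma~\ref{lem:unique} applies to each $f_i\Psi$, since $f_i$ is surjective and commutes with $H$ and $g$. So $f_i\Psi=\Psi L_i$ for some increasing affine maps $L_i$.

Let $\Gamma$ be the group of affine bijections $S$ of $\R$ with $\Psi S=\Psi$. Since $\Psi$ is continuous and not constant, $\Gamma$ contains no contraction, so it consists of isometries. For the same reason its translations form an infinite cyclic group. Lemma~\ref{lem:unique} also applies to $t\mapsto\Psi(-t)$, and shows that $\Gamma$ contains a reflection. After an increasing affine change of variable we therefore have
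\[
\Gamma=\{t\mapsto\pm t+2n:n\in\Z\}.
\]
In this variable $\Psi$ is even and $2$-periodic. Write $L_i(t)=a_it+b_i$ with $a_i>0$.

For $S\in\Gamma$ we have $\Psi L_iS=f_i\Psi S=\Psi L_i$, so $L_iSL_i^{-1}\in\Gamma$. The choices $S(t)=t+2$ and $S(t)=-t$ show that $a_i$ and $b_i$ are integers. Finally, $\Psi L_iL_j=f_if_j\Psi=\Psi L_jL_i$. So $\Gamma$ contains $L_iL_j(L_jL_i)^{-1}$, which is the translation by $(a_i-1)b_j-(a_j-1)b_i$. This number is therefore even, and (2) holds.
\end{proof}

\section{Common fixed points}\label{sec:fixed}

We now come to the two fixed point theorems. The first assumes nothing about the individual maps beyond continuity. The second contains the answer to Problem~\ref{prob:main}.

\begin{theorem}\label{th:general}
A commuting system whose product is regular and has finite entropy has a common fixed point. In particular, this holds if the product is piecewise $C^1$ or piecewise monotone.
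\end{theorem}

\begin{theorem}\label{th:main}
Every commuting family of piecewise $C^1$ interval maps has a common fixed point. Every commuting family of piecewise monotone interval maps has a common fixed point.
\end{theorem}

\subsection{Maps which share an iterate with their product}\label{sec:iterates}
Case (1) of the dichotomy is settled by two classical results. A \emph{continuum} is a nonempty compact connected metric space, and we call it \emph{chainable} if it is an inverse limit of intervals.

\begin{theorem}\label{th:classical}
\begin{enumerate}
\item \textup{(Smith; see~\cite[Chapter III, Section 7]{Bredon})} Let a cyclic group of prime order $\ell$ act on a finite-dimensional compact metric space which has the \v{C}ech cohomology of a point with coefficients in $\Z/\ell\Z$. Then the fixed point set also has that cohomology. In particular it is nonempty and connected.
\item \textup{(Hamilton~\cite{Hamilton})} Every continuous self-map of a chainable continuum has a fixed point.
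\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:smith}
Let $f_1,\ldots,f_k$ be a commuting system. Suppose that for each $i$ there are $a\geq1$ and $b\geq0$ with $f_i^a=h^b$. Then the system has a common fixed point.
\end{proposition}

\begin{proof}
Let $X$ be the space of all backward orbit branches for $h$, with the product topology. It is a continuum, and each of its subcontinua is the inverse limit of its coordinate projections. So each subcontinuum is chainable. It therefore has dimension at most one and the \v{C}ech cohomology of a point.

Let $F_i:X\to X$ apply $f_i$ in every coordinate. The $F_i$ commute and their composition is the shift homeomorphism $\sigma(x_0,x_1,\ldots)=(h(x_0),x_0,x_1,\ldots)$. So they are homeomorphisms and generate an abelian group $G$. By hypothesis the powers of $\sigma$ form a subgroup of finite index. Thus the torsion subgroup $\Theta$ of $G$ is finite and $G/\Theta$ is cyclic.

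Choose subgroups $\{1\}=\Theta_0\subset\cdots\subset\Theta_n=\Theta$ whose successive quotients have prime order, and let $Y_j$ be the set of points fixed by all of $\Theta_j$. Each $Y_j$ is invariant under $G$, and $Y_{j+1}$ is the fixed point set of $\Theta_{j+1}/\Theta_j$ acting on $Y_j$. By Theorem~\ref{th:classical}(1) and induction, $Y_n$ is a continuum. By Theorem~\ref{th:classical}(2), a generator of $G/\Theta$ fixes a point of $Y_n$. This point is fixed by $G$, so its first coordinate is fixed by all the $f_i$.
\end{proof}

\subsection{Proofs of the fixed point theorems}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Suppose that there is no common fixed point. By Theorem~\ref{th:model} we may assume that the product is also exact, so Theorem~\ref{th:dichotomy} applies. Proposition~\ref{prop:smith} rules out case (1). Let $\Psi$, $a_i$, $b_i$ be as in case (2).

Suppose first that all $a_i$ are odd. Then $\frac12a_i+b_i\in\frac12+\Z$ for each $i$. An even $2$-periodic function is constant on $\frac12+\Z$, so $\Psi(\frac12)$ is a common fixed point.

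Now suppose that some $a_j$ is even. For each $i$ we have $(a_i-1)b_j\equiv b_i\pmod2$, and hence $a_ib_j+b_i\equiv b_j\pmod2$. So $\Psi(b_j)$ is a common fixed point.

Both cases contradict our assumption. The last sentence of the theorem follows from Lemma~\ref{lem:regular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:regular} and Theorem~\ref{th:general}, every finite subfamily has a common fixed point. The fixed point sets are compact, so the whole family has one.
\end{proof}

\begin{remark}
Regularity cannot be omitted from Theorem~\ref{th:general}, and ``piecewise $C^1$'' cannot be replaced by ``Lipschitz'' in Theorem~\ref{th:main}. Both facts follow from Huneke's Lipschitz pair~\cite{Huneke}, whose product has finite entropy.
\end{remark}

\section{Open Problems}\label{sec:open}

The theorems of Schwartz, Folkman and Joichi restrict only one of the two maps. Our proof uses properties of the product, and so it does not answer the following question.

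\begin{problem}
Let $f$ be a $C^1$ or piecewise monotone interval map. Does $f$ have a common fixed point with every continuous interval map which commutes with it?
\end{problem}

A differentiable map need not be monotone near a point where its derivative is nonzero, so it need not be regular. Thus there is still room between Theorem~\ref{th:main} and the known counterexamples.

\begin{problem}
Must two commuting everywhere differentiable interval maps have a common fixed point?
\end{problem}

Finite entropy was used only to exclude wandering arcs in Lemma~\ref{lem:wandering}.

\begin{problem}
Do Theorems~\ref{th:dichotomy} and~\ref{th:general} hold for regular products of infinite entropy?
\end{problem}

\end{document}
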